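\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{palatino}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\inp}{in}
\DeclareMathOperator{\new}{new}
\DeclareMathOperator{\wt}{wt}

\title{Cubic subgraphs are forced at\\ $n\log\log n/\log(1+\sqrt3)$ edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the maximum number of edges in an $n$-vertex graph with no $3$-regular subgraph is $(1+o(1))\,n\log\log n/\log(1+\sqrt3)$. This gives an asymptotic formula in the first nontrivial case of the Erd\H{o}s--Sauer problem. We also prove the corresponding lower bound for $k$-regular subgraphs, for every $k\ge3$.
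\end{abstract}

\section{Introduction}

A graph is \emph{$k$-regular} if it is nonempty and all its degrees equal $k$, and it is \emph{cubic} if it is $3$-regular. One can ask how many edges force a $k$-regular subgraph either in a typical graph or in every graph.

For typical graphs, Bollob\'as, Kim and Verstra\"ete \cite{BKV} showed that the threshold in $G(n,p)$ has order $1/n$, and Letzter \cite{Letzter} proved that it is sharp for every $k\ge3$. For large $k$ it was located within a very small error in \cite{MMP}.

The question for every graph was asked by Erd\H{o}s and Sauer \cite{Erdos} in 1975. Let $f_k(n)$ be the maximum number of edges in an $n$-vertex graph with no $k$-regular subgraph. Clearly $f_2(n)=n-1$. For $k\ge3$, Pyber, R\"odl and Szemer\'edi \cite{PRS} showed by a random construction that $f_k(n)=\Omega(n\log\log n)$. The following two upper bounds will be used here. Logarithms are natural unless a base is shown.

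\begin{thm}[Pyber \cite{Pyber}]\label{pyber}
Every $n$-vertex graph with average degree greater than $32k^2\log_2n$ has a $k$-regular subgraph.
\end{thm}

\begin{thm}[Janzer and Sudakov \cite{JS}]\label{js}
For every $k$ there is $C_k$ such that, for all large $\Delta$, every graph with maximum degree at most $\Delta$ and average degree at least $C_k\log\log\Delta$ has a $k$-regular subgraph.
\end{thm}

Chakraborti, Janzer, Methuku and Montgomery \cite{CJMM} then proved that, for large $n$, $f_k(n)$ is within an absolute constant factor of $k^2n\log\log n$. These results leave open, for each $k\ge3$, whether $f_k(n)/(n\log\log n)$ has a limit. The main goal of this paper is to find the limit for cubic subgraphs.

\begin{thm}\label{main}
\[
f_3(n)=(1+o(1))\,\frac{n\log\log n}{\log(1+\sqrt3)}.
\]
\end{thm}

The constant is the location of a sharp threshold. Consider the random graph of \cite{PRS}, in which almost every vertex picks one neighbour in each of a sequence of layers, and the logarithms of the degrees grow by a factor $b$ from one layer to the next. We shall see that for $b>1+\sqrt3$ it has no cubic subgraph, with probability tending to $1$. Theorem \ref{main} shows that for $b<1+\sqrt3$ it has one, and that so does every other graph with as many edges. The lower bound extends to all $k$.

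\begin{thm}\label{lower}
Let $k\ge3$, and let $b_k>1$ be the solution of $\sum_{s=1}^{k-1}(1-b^{-s})=\frac{k}{k-1}$. Then $f_k(n)\ge(1-o(1))\,n\log\log n/\log b_k$.
\end{thm}

Note that $b_3=1+\sqrt3$. Our upper bound uses a construction special to cubic graphs, and we do not know whether Theorem \ref{lower} is tight for $k\ge4$.

The proof draws on several earlier ideas. Finding regular subhypergraphs from sunflowers of matchings is a method of \cite{JST,CJMM}. It does not reach the threshold, and we use it only to clean the graph. Our cubic subgraph is assembled from long cycles, glued along every fourth edge as in a construction of Janzer \cite{Janzer}. The space in which the assembly takes place is a relative of the Kikuchi graphs used for the hypergraph Moore bound \cite{GKM,Moore}. We pass to an expander by an extremal choice, in the spirit of \cite{Tomon}, and we use the spread sets and shrinking fragments of \cite{ALWZ,FKNP}. The main new ingredient is Lemma \ref{closing}. It produces a closed walk that uses each vertex only once, which gives exact degrees rather than degrees modulo an integer.

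\subsection{The Structure of the Paper}
Section \ref{pre} contains an outline of the proof and the lemmas that it needs. The upper bound in Theorem \ref{main} is proved in Section \ref{proofs}. Theorem \ref{lower} is proved in Section \ref{construction}.

\section{Preliminaries}\label{pre}

We begin with an outline. Suppose that a graph has more edges than Theorem \ref{main} allows. Then many of its vertices have three neighbours whose degrees $d_1\le d_2\le d_3$ satisfy $(d_1d_2)^2\ge d_3^{1+\eps}$. These triples form a $3$-partite hypergraph, in which we want a $3$-regular subhypergraph. Using further neighbours of the same vertices, we may assume that the hypergraph has no small dense parts.

We regard the hypergraph as a bipartite graph on the first two parts, with edges coloured by the third. We build the subhypergraph by laying down edges along one long cycle at a time, and call the collection of unfinished vertices the \emph{state}. The inequality between the degrees ensures that a random state offers many ways to continue. It remains to return to the initial state without using any vertex twice.

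For this we find two families of states which use disjoint sets of vertices and lie in a common larger family, such that a random walk mixes quickly on each of the three. Mixing on the large family joins the two small ones. Mixing within each small family then lets us prescribe the two ends of the connection. Two disjoint connections, in opposite directions, form the required closed walk.

\subsection{Tools}

Throughout, $n$ is large and $V$ is a set with at most $n$ elements. The random set $V_q$ contains each element independently with probability $q$. We write $H$, $I$ and $D(\cdot\|\cdot)$ for entropy, mutual information and relative entropy; inside $D$, a random variable stands for its law. A \emph{value} of a random variable is one taken with positive probability.

A random set $S\subseteq V$ is \emph{$u$-spread} if $\Pr[T\subseteq S]\le u^{|T|}$ for all $T$. Conditioning such a set on an event of probability $c$ leaves it $(u/c)$-spread. If $S'$ is $u'$-spread conditionally on $S$, then $S\cup S'$ is $(u+u')$-spread.

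\begin{lemma}[Spread lemma \cite{ALWZ,FKNP}; see also \cite{MNSZ}]\label{spread}
There is an absolute constant $C$ such that, if $S$ is $u$-spread, $j\in\mathbb N$ and $Cju\log n\le q\le1$, then $V_q$ contains a value of $S$ with probability at least $1-2^{-j}$.
\end{lemma}

The first part of the next lemma is the usual peeling into spread pieces, as in \cite{KZ}.

\begin{lemma}\label{kernel}
Let $S\subseteq V$ be a random set and let $0<u<1$.
\begin{enumerate}
\item[(i)] There is a function $K=K(S)\subseteq S$ such that $H(K)\le\Ex|K|\log(1/u)+1$ and, given any value of $K$, the set $S\setminus K$ is $u$-spread.
\item[(ii)] Suppose that the law of $(Y,S)$ has relative entropy at most $\kappa$ with respect to a law in which $S$ is $u$-spread given $Y$. Then every random $K\subseteq S$ satisfies $\Ex|K|\log(1/u)\le H(K\mid Y)+\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) At stage $i$, let $z_i$ be the total probability of the values of $S$ not yet treated. Choose a maximal set $K_i$ such that the untreated values containing $K_i$ have total probability at least $u^{|K_i|}z_i$, and put $K=K_i$ on these values. Maximality gives the spread property, and
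\[
H(K)\le\Ex|K|\log(1/u)+\sum_i(z_i-z_{i+1})\log(1/z_i).
\]
The last sum is at most $\int_0^1\log(1/z)\,dz=1$.

(ii) Extend the second law using the same conditional law of $K$ given $(Y,S)$. Under it, each set $T$ equals $K$ with probability at most $u^{|T|}$ given $Y$. Apply the data processing inequality to $(Y,K)$.
\end{proof}

Hypergraphs may have repeated edges. The next argument is from \cite{JST,CJMM}.

\begin{lemma}\label{sunflower}
Let $\Delta\ge\log^{10}n$. A $3$-uniform hypergraph with $N\ge1$ vertices, maximum degree at most $\Delta$, and $e$ edges, where $\Delta^{0.9}N\le e\le n$, has a $3$-regular subhypergraph.
\end{lemma}

\begin{proof}
Let $t=\lceil e/(6\Delta)\rceil$. Choosing edges greedily gives at least $(e/2t)^t\ge(\Delta^{0.9}/2)^t$ matchings of size $t$. They have at most $\binom N{3t}\le(6\Delta^{0.1})^{3t}$ different vertex sets, so at least $\Delta^{t/2}$ of them have the same vertex set. For an absolute constant $C$, any family of more than $(C\log 2t)^t$ sets of size $t$ has three members with equal pairwise intersections \cite{ALWZ,Rao}. Take three such matchings and discard their common edges.
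\end{proof}

\begin{cor}\label{separate}
Consider a bipartite graph with parts $A\neq\emptyset$ and $B$, at most $n$ vertices, and no cubic subgraph. Let $d(v)\ge\deg v$ for $v\in B$, where $\sum_vd(v)\le|A|\log n$. Then fewer than half of the vertices of $A$ have three neighbours whose $d$-values lie in a common interval $[x,x^{1.01}]$ with $x\ge\log^{100}n$.
\end{cor}

\begin{proof}
Each relevant interval lies in one of $O(\log\log n)$ fixed intervals $[y,y^{1.03}]$ with $y\ge\log^{100}n$. If the statement fails, one of these serves $|A|/\log n$ vertices of $A$. Their triples of neighbours form a hypergraph with at most $|A|\log n/y$ vertices and maximum degree at most $y^{1.03}$. By Lemma \ref{sunflower} it has a $3$-regular subhypergraph, which corresponds to a cubic subgraph.
\end{proof}

\subsection{Main Lemmas}

Fix $m\ge1$ and an integer $\Lambda$ with $\log^2n\le\Lambda\le n$, and put
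\[
\alpha=\Lambda^{-3},\qquad\beta=\Lambda^{-5},\qquad w=\Lambda^{-10^4},\qquad\delta=\log^{-4}n.
\]

\begin{define}\label{system}
A \emph{system} on $V$ consists of the following.
\begin{itemize}
\item At most $n^2$ \emph{particles}, each with a nonempty support in $V$. A \emph{state} $x$ is a set of particles with disjoint supports, and $V(x)$ is the union of these supports.
\item Finitely many \emph{moves}. A move $a$ has a set $V(a)$ of at most $\Lambda$ vertices and an \emph{input} $\inp(a)$, which is a nonempty state supported in $V(a)$. We put $\new(a)=V(a)\setminus V(\inp(a))$.
\item A permutation $\sigma$ of the moves such that $\sigma^6$ is the identity, $V(\sigma a)=V(a)$, and $V(a)=\bigcup_i\new(\sigma^ia)$.
\end{itemize}
\end{define}

Two moves are \emph{disjoint} if their vertex sets are. A move $a$ is \emph{applicable} at $x$ if $\inp(a)\subseteq x$ and $\new(a)\cap V(x)=\emptyset$. It leads to the state $xa=(x\setminus\inp(a))\cup\inp(\sigma a)$. We say that it \emph{introduces} $\new(a)$ and \emph{releases} $\new(\sigma a)$. A \emph{line} is an orbit of the map $(x,a)\mapsto(xa,\sigma a)$ on applicable pairs; it has at most six elements.

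A \emph{route} $P$ is a sequence $x_0,a_1,x_1,\dots,a_j,x_j$ with $x_i=x_{i-1}a_i$. It is \emph{simple} if $V(x_0),\new(a_1),\dots,\new(a_j)$ are pairwise disjoint, and $V(P)$ is the union of these sets. Replacing $\sigma$ by $\sigma^{-1}$ gives the \emph{reversed} system. It has the same lines, and its simple routes are the original ones read backwards, with $\sigma a_i$ in place of $a_i$.

Given rates $r(a)\in[0,1]$, call a state $x$ \emph{tame} if $|x|\le m$ and the following hold.
\begin{enumerate}
\item[(T1)] For each $v\in V$, the moves with $\inp(a)\subseteq x$ and $v\in V(a)$ have total rate at most $1$.
\item[(T2)] For each nonempty $S\subseteq V$ we have $\sum_F\prod_{a\in F}r(a)\le w^{|S|}$. Here $F$ ranges over sets of disjoint moves with inputs contained in $x$, such that the sets $\new(a)$, $a\in F$, all meet $S$ and together cover $S$.
\end{enumerate}
Tameness is preserved by deleting particles and by lowering rates.

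\begin{define}
A \emph{chamber} $\tau=(W,r,\pi_\tau)$ consists of a \emph{pool} $W\subseteq V$, rates $r$, and a distribution $\pi_\tau$ on tame states, such that all states of positive probability and all moves of positive rate lie within $W$. The \emph{flow} of a line $\ell$ is
\[
\phi_\tau(\ell)=\Big(\sum_{(x,a)\in\ell}\frac1{\pi_\tau(x)r(a)}\Big)^{-1},
\]
or $0$ if a denominator vanishes. We put $h(\tau)=\sum_\ell\phi_\tau(\ell)$.
\end{define}

\begin{lemma}[Closing lemma]\label{closing}
Suppose that, with probability at least $1/2$, the set $V_\delta$ is the pool of a chamber with $h\ge m/\Lambda$. Then there is a route with at least one move which ends at its initial state and introduces no vertex twice.
\end{lemma}

The rest of this section proves Lemma \ref{closing}. A \emph{mixture} is a random chamber $\tau$ with finitely many values, together with a state $X$ drawn from $\pi_\tau$. Write $\pi$ for the law of $X$. If $\rho$ is another law for $(\tau,X)$, with density $f$ and marginals $\rho_1,\rho_2$, put
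\[
\cE(\rho)=\Ex_\tau\sum_\ell\phi_\tau(\ell)\Big(\max_{(x,a)\in\ell}\sqrt{f(\tau,x)}-\min_{(x,a)\in\ell}\sqrt{f(\tau,x)}\Big)^2 .
\]
The mixture is \emph{expanding} if every such $\rho$ satisfies
\begin{equation}\label{expand}
\cE(\rho)\ge\beta\big(D(\rho_2\|\pi)-\tfrac12D(\rho_1\|\tau)\big).
\end{equation}
If $\rho$ is obtained by conditioning on $X=x$, then the right side is at least $\frac\beta2\log(1/\pi(x))$, and the left side is at most $n$ by (T1). Hence, in an expanding mixture,
\begin{equation}\label{minprob}
\log(1/\pi(x))\le n^7\quad\text{whenever }\pi(x)>0.
\end{equation}
No line passes through the empty state, so the same argument gives $\pi(\emptyset)\in\{0,1\}$.

Call a chamber \emph{open} if $\pi_\tau(\{x:v\in V(x)\})\le1/3$ for every $v$.

\begin{lemma}\label{select}
Under the hypothesis of Lemma \ref{closing} there is an expanding mixture with $\pi(\emptyset)=0$ such that each of its chambers is expanding on its own, $\tau$ is open with probability at least $1/2$, and two of its open chambers have disjoint pools.
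\end{lemma}

\begin{proof}
Choose a mixture that maximises
\[
\Psi=\Ex\big[h(\tau)-\alpha H(\pi_\tau)-\alpha|X|\big]-\beta H(X)-\tfrac\beta2D(W\|V_\delta).
\]
The maximum is attained. Indeed, the chambers form a compact set, and $\Psi$ is a continuous function of the averages of finitely many continuous functions on this set, so Carath\'eodory's theorem applies. The hypothesis gives a mixture with $h\ge m/\Lambda$ and $D(W\|V_\delta)\le\log2$. Since $H(X)\le3m\log n$, the maximum is positive.

\emph{Expansion.} Let $\rho$ have density $f$, and let $B$ be a bit which equals $1$ with probability $\eps f(\tau,X)$. Conditioning on $B$, with pools and rates unchanged, gives two mixtures. The weighted average of their values of $\Psi$ is at most the maximum.

For a line $\ell$ of positive flow in $\tau$, let $A_\ell$ and $M_\ell$ be the arithmetic and harmonic means of $f$ on $\ell$, with weights $\phi_\tau(\ell)/(\pi_\tau(x)r(a))$. On average, the conditioning changes $\Ex h$ by $-\eps\Ex\sum_\ell\phi_\tau(\ell)(A_\ell-M_\ell)+O(\eps^2)$. It changes the other terms by
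\[
\alpha I(B;X\mid\tau)+\beta I(B;X)-\tfrac\beta2I(B;W),
\]
and $I(B;W)\le I(B;\tau)$. If $f$ has minimum $s>0$ and maximum $t$ on $\ell$, then $A_\ell+st/M_\ell\le s+t$, so $A_\ell-M_\ell\le(\sqrt t-\sqrt s)^2$. This also holds when $s=0$. Dividing by $\eps$ and letting $\eps\to0$, we get
\[
\cE(\rho)\ge\alpha\,\Ex_{\tau\sim\rho_1}D\big(\rho(\cdot\mid\tau)\|\pi_\tau\big)+\beta D(\rho_2\|\pi)-\tfrac\beta2D(\rho_1\|\tau).
\]
This implies \eqref{expand}. Taking $f=1$ outside one chamber shows that this chamber is expanding. As $\Psi>0$, we cannot have $\pi(\emptyset)=1$, so $\pi(\emptyset)=0$.

\emph{Open chambers.} Given a set $T=T(\tau)\subseteq V$, \emph{clear} it as follows. Set the rate of each move meeting $T$ to zero, split the chamber by conditioning on the set of particles meeting $T$, and delete these particles. Let $Z$ be the number of particles deleted from $X$.

Every line whose moves contain $v$ has a move that introduces $v$. By (T2), these lines have total flow at most $w$. Thus $\Ex h$ falls by at most $w\Ex|T|$. The new state is determined by the old one and a set of $Z$ vertices, so $H(X)$ rises by at most $\Ex Z\log n+1$. The average of $H(\pi_\tau)$ does not rise. Hence clearing changes $\Psi$ by at least
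\begin{equation}\label{clear}
\tfrac\alpha2\Ex Z-w\Ex|T|-\beta.
\end{equation}
If $\tau$ were open with probability less than $1/2$, we could choose $T$ with $|T|\le1$ and $\Ex Z\ge1/6$. Then \eqref{clear} would be positive, a contradiction.

\emph{Disjoint pools.} Apply Lemma \ref{kernel}(i), with $u=\log^{-2}n$, to the pool of $\tau$ conditioned on being open. Put $T=K(W)$ for open chambers and $T=\emptyset$ for the others. Suppose that $T\ne\emptyset$ for all open chambers, so that $\Ex|T|\ge1/2$. Clear $T$ and then remove it from the pool. This lowers $D(W\|V_\delta)$ by at least
\[
\Ex|T|\log\tfrac{1-\delta}{\delta}-H(T)\ge\Ex|T|\log\log n-2.
\]
Together with \eqref{clear}, this increases $\Psi$, a contradiction. So $\emptyset$ is a value of $K$, and there is a $u$-spread distribution on pools of open chambers. By Lemma \ref{spread}, with positive probability both $V_{1/2}$ and its complement contain such a pool.
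\end{proof}

We next define a random walk for a mixture. Let $x$ be a state with $\pi(x)>0$, and let $S\subseteq V$. A \emph{round from $x$ avoiding $S$} is the following process.

Draw $\tau$ from its conditional law given $X=x$. Put $t_0=1/(12\Lambda)$, and run for time $U$, the minimum of $t_0$ and an independent exponential variable with mean $t_0$. Each move $a$ rings at the times of an independent Poisson process with rate $r(a)$, and each ring adds one move to a \emph{record}, which is initially empty. A line is \emph{free} if no recorded move both meets the moves of the line and has its input contained in a state of the line. Suppose that $a$ rings when the state is $y$, that $a$ is applicable, that the line $\ell$ of $(y,a)$ is free, and that $\new(a)\cap S=\emptyset$. Then, with probability $\phi_\tau(\ell)/(2\pi_\tau(y)r(a))\le1/2$, we perform $a$ and record $\sigma a$. In every other case we just record $a$.

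\begin{lemma}\label{round}
Rounds have the following properties.
\begin{enumerate}
\item[(i)] The moves performed are disjoint and applicable at $x$. The set of introduced vertices is $w$-spread.
\item[(ii)] If $S=\emptyset$ and the initial state has law $\pi$, then so does the final state. Given the final state, the set of released vertices is $w$-spread.
\item[(iii)] A round from $x$ avoiding $S$ has relative entropy at most $w|S|$ with respect to a round from $x$ avoiding $\emptyset$.
\item[(iv)] Suppose that the mixture is expanding. For any joint law of the initial state $X$ and the set $S$, the final state $X'$ satisfies
\[
D(X'\|\pi)\le(1-\Lambda^{-7})D(X\|\pi)+w\Ex|S|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
After $a$ is performed, the recorded move $\sigma a$ has its input in the current state, and it blocks all later moves that meet $a$. With (T2), this gives (i).

For (ii), fix $\tau$. If the state has law $\pi_\tau$ independently of the record, then the next ring preserves this. Indeed, for $(y,a)$ on a free line, the outcome ``state $y$, record $a$'' loses flux $\phi_\tau(\ell)/2$ to the next pair on the line, and gains the same amount from the previous pair. So the final state has law $\pi_\tau$ and, given $U$, the record is an independent Poisson collection with intensities $Ur(a)$. The released vertices are the sets $\new(\sigma a)$ for disjoint recorded moves $\sigma a$ whose inputs lie in the final state. Now apply (T2).

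For (iii), the rings affected by $S$ have total rate at most $w|S|$ by (T2), and each contributes at most $\log2$.

For (iv), put $F=D(X\|\pi)$ and $\eta=w\Ex|S|$. Let $X_t$ be the state at time $t$, ignoring the stopping at $U$. Let $\rho_t$ be the law of $(\tau,X_t)$, let $f$ be its density, and let $D_t$ be its relative entropy with respect to the mixture. Let $K_t$ be the expected relative entropy of the record, given $(\tau,X_t)$, with respect to its Poisson law. By (ii) and (iii), applied up to time $t$, we have $D_t+K_t\le F+\eta$. Thus
\[
G_t:=F+\eta-D(X_t\|\pi)\ge F+\eta-D_t\ge K_t\ge0 .
\]

Fix $t>0$, a chamber $\tau$, and a pair $(y,a)$ on a line $\ell$ of positive flow. Let $b$ be the probability that $\ell$ is free under the Poisson law. It depends only on the line, and $b\ge\ee^{-6\Lambda t_0}\ge1/2$ by (T1). Given $\tau$ and $X_t=y$, let $b'$ be the true probability that $\ell$ is free, and $b''$ the probability that also $\new(a)\cap S=\emptyset$. The probability flux through $(\tau,y,a)$ is $J=\Pr[\tau]f(\tau,y)\phi_\tau(\ell)b''/2$. Define $J_0$ in the same way with $b$ in place of $b''$. Put $s=\frac12\log(f(\tau,ya)/f(\tau,y))$. The inequality $Js\le(J-J_0)^2/J_0+J_0(\ee^s-1)$ gives
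\[
D_t'=2\sum Js\le2\sum\rho_t(\tau,y)r(a)(b''-b)^2+2\sum J_0(\ee^s-1).
\]
Around one line, the last term adds up to
\[
-\tfrac b2\Pr[\tau]\phi_\tau(\ell)\sum_{(y,a)\in\ell}\big(\sqrt{f(\tau,ya)}-\sqrt{f(\tau,y)}\big)^2,
\]
so in total it is at most $-\cE(\rho_t)/24$.

In the other term, use $(b''-b)^2\le2(b'-b)^2+2(b'-b'')$. By Pinsker's inequality, $2(b'-b)^2$ is at most the relative entropy of the part of the record that meets $V(a)$. By (T1), any one move is counted in this way with total weight $\sum r(a)\le\Lambda$. The Poisson law is a product measure, so Shearer's inequality for relative entropy gives $\sum\rho_t\,r\cdot2(b'-b)^2\le\Lambda K_t$. By (T2), $\sum\rho_t\,r\,(b'-b'')\le\eta$. Hence
\[
D_t'\le-\cE(\rho_t)/24+2\Lambda K_t+4\eta .
\]

The law of $\tau$ is constant during the round and has relative entropy at most $F$. So \eqref{expand} gives $\cE(\rho_t)\ge\beta(F/2-G_t)$, and $-D_t'\ge\beta F/48-3\Lambda G_t-4\eta$. Therefore
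\[
\Ex G_U\ge\eta+\int_0^{t_0}\ee^{-t/t_0}(-D_t')\,dt\ge\frac{\beta t_0F}{100}-3\Lambda t_0\,\Ex G_U .
\]
It follows that $\Ex G_U\ge\Lambda^{-7}F$, and convexity of relative entropy gives (iv).
\end{proof}

The following lemma extends a spread family of simple routes to almost any prescribed final state.

\begin{lemma}\label{funnel}
Consider an expanding mixture, and a set $Z$ disjoint from all its pools. Let $P$ be a random simple route ending in the support of $\pi$, such that $V(P)\setminus Z$ is $u_0$-spread, where $\Lambda^{10}w\le u_0\le\Lambda^{-240}$. Put $q=u_0^{1/4}$. Then the following holds for a set of states $y$ of $\pi$-measure at least $0.9$. With probability at least $0.99$, some value of $P$ extends to a simple route $P'$ ending at $y$, with $V(P')\subseteq V_q\cup Z\cup V(y)$.
\end{lemma}

\begin{proof}
Call a pair $(y,S)$ \emph{$(q,\eps)$-good} if, with probability at least $1-\eps$, there is such an extension with $V(P')\subseteq V_q\cup Z\cup V(y)\cup S$. Put
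\[
T_0=\Lambda^8,\qquad T=\Lambda^9,\qquad u=2u_0^{1/3},\qquad q_0=\Lambda^{10}u,\qquad\eps_t=3^{t-T}/100.
\]
By Lemma \ref{spread}, $V_{q_0}$ contains a value of any given $u$-spread set with probability at least $1-\eps_0$.

Let $X_0$ be the end of $P$, and let $S_0=V(P)\setminus Z$. Given $(X_t,S_t)$, run a round from $X_t$ avoiding $S_t$. Suppose that it ends at $X_{t+1}$, introduces $R_t$, and releases $C_t$. Let $B_t$ be the indicator that $(X_{t+1},S_t\cup C_t)$ is $((2t+1)q_0,2\eps_t)$-good. Conditionally on each value of $(X_{t+1},B_t)$, apply Lemma \ref{kernel}(i) to $S_t\cup C_t$, and let $S_{t+1}$ be the resulting subset. With $a_t=\Ex|S_t|$, we have
\begin{equation}\label{small}
H(S_t\mid X_t)\le a_t\log(1/u)+2\qquad(t\ge1).
\end{equation}

\emph{Goodness is preserved.} We show by induction that $(X_t,S_t)$ is $(2tq_0,\eps_t)$-good with probability at least $1-tw/u$. This is clear for $t=0$. Condition on a good value of $(X_t,S_t)$. Call a set $R$ \emph{harmful} if the extension fails to exist with probability more than $2\eps_t$ when $V_{(2t+1)q_0}\setminus R$ is used as the random set.

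Suppose that $R_t$ is harmful with probability at least $w/u$. Conditioned on this, it is $u$-spread. So an independent copy $V'_{q_0}$ contains a harmful set with probability at least $1/2$, and $V_{(2t+1)q_0}\setminus V'_{q_0}$ fails with probability more than $\eps_t$. But this set has density at least $2tq_0$, contradicting goodness.

If $R_t$ is not harmful, then $B_t=1$, because the moves of the round can be appended to any extension that avoids $R_t$. Finally, given $X_{t+1}$, $S_{t+1}$ and $B_t=1$, the set $(S_t\cup C_t)\setminus S_{t+1}$ is $u$-spread. A fresh copy of $V_{q_0}$ contains one of its values with probability at least $1-\eps_0$. So $(X_{t+1},S_{t+1})$ is $((2t+2)q_0,2\eps_t+\eps_0)$-good, which completes the induction.

\emph{The set $S_t$ disappears.} Let $t\ge2T_0$, put $s=t-T_0$, and let $A$ be the maximum of $a_i$ over $t-2T_0\le i<t$. By \eqref{minprob} and Lemma \ref{round}(iv), applied conditionally on the past,
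\begin{equation}\label{mixed}
\Ex\,D\big((X_t\mid S_s)\,\|\,\pi\big)\le o(1)+T_0wA,\qquad D(X_s\|\pi)\le o(1)+T_0wA.
\end{equation}
Write $S_t$ as a disjoint union of $S'\subseteq S_s$ and $S''\subseteq C:=C_s\cup\dots\cup C_{t-1}$.

The set $S_s$ lies in $S_0\cup R_0\cup\dots\cup R_{s-1}$, so it is $2u_0$-spread. By \eqref{mixed}, the pair $(X_t,S_s)$ has relative entropy at most $1+T_0wA$ with respect to a law in which $S_s$ has the same distribution and is independent of $X_t$.

By \eqref{mixed} and Lemma \ref{round}(iii), the pair $(X_t,C)$ has relative entropy at most $1+2T_0wA$ with respect to the same pair for stationary rounds avoiding $\emptyset$. For those rounds, $C$ is $T_0w$-spread given $X_t$, by Lemma \ref{round}(ii) and the Markov property.

By \eqref{small}, each of $H(S'\mid X_t)$ and $H(S''\mid X_t)$ is at most $a_t\log(2/u)+2$. Apply Lemma \ref{kernel}(ii) to $S'$ and to $S''$, with parameter $2u_0=u^3/4$, and add:
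\[
a_t\log(4/u^3)\le2a_t\log(2/u)+6+3T_0wA .
\]
Thus $a_t\le(6+A)/1000$. Since $a_i\le n$ for all $i$, iteration gives $a_t\le0.01$ for $T/2\le t\le T$.

So, with probability at least $0.98$, $S_T=\emptyset$ and $(X_T,\emptyset)$ is $(2Tq_0,0.01)$-good. We have $2Tq_0\le q$, and $D(X_T\|\pi)=o(1)$ by \eqref{mixed}. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{closing}]
Take the mixture of Lemma \ref{select}, with open chambers $\tau_1,\tau_2$ whose pools are disjoint. It has the same properties in the reversed system.

We first show that in an open chamber, $V(X)$ is $w^{1/2}$-spread after conditioning on an event of probability $1-o(1)$. Realise $X$ as the end of $\Lambda^9$ stationary rounds in this chamber. By \eqref{minprob} and Lemma \ref{round}(iv), after $\Lambda^8$ rounds from any state, a given vertex is occupied with probability at most $1/2$. So, with probability at least $1-n2^{-\Lambda}$, no vertex stays occupied throughout. Then $V(X)$ lies in the set of introduced vertices, which is $\Lambda^9w$-spread.

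We can therefore apply Lemma \ref{funnel} to the mixture, with $Z=\emptyset$ and $u_0=w^{1/2}$, starting from a route of length zero in $\tau_1$. Do the same from $\tau_2$ in the reversed system. The states $y$ for which both conclusions hold have $\pi$-measure at least $0.8$. As open chambers have probability at least $1/2$, we can draw such a $y$ so that $V(y)$ is $4w^{1/2}$-spread. Use two disjoint random sets, each distributed as $V_{w^{1/8}}$, condition on both extensions existing, and join them at $y$. This gives a random simple route from the support of $\pi_{\tau_1}$ to that of $\pi_{\tau_2}$, whose vertex set is $w^{1/9}$-spread.

Apply Lemma \ref{funnel} to this route in the single chamber $\tau_2$. For a set of $y_2$ of $\pi_{\tau_2}$-measure at least $0.9$, we get a random simple route $P$ from the support of $\pi_{\tau_1}$ to $y_2$, such that $V(P)\setminus V(y_2)$ is $w^{1/37}$-spread. Apply the lemma to $P$ in the reversed system and the single chamber $\tau_1$, with $Z=V(y_2)$. This is allowed because the pools are disjoint.

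Put $q=w^{1/148}$. We have shown that the following holds for a set of pairs $(y_1,y_2)$ of $\pi_{\tau_1}\times\pi_{\tau_2}$-measure at least $0.81$: with probability at least $0.99$, there is a simple route from $y_1$ to $y_2$ within $V_q\cup V(y_1)\cup V(y_2)$. By symmetry, the same is true for routes from $y_2$ to $y_1$. Choose a pair with both properties, and use two disjoint copies of $V_q$. The two routes together introduce no vertex twice. They contain a move, since $y_1$ and $y_2$ are disjoint and nonempty.
\end{proof}

\section{Proof of the main theorem}\label{proofs}

\subsection{Regular subhypergraphs at the threshold}

Consider a $3$-partite $3$-uniform hypergraph with parts $B_1,B_2,B_3$ and edge set $E$, together with numbers $d_1\le d_2\le d_3$ and an integer $\mu$. A \emph{dense piece} is a set of at most $d_3^4$ edges whose projection to two of the parts is a $\mu$-regular multigraph.

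\begin{lemma}\label{window}
Suppose that $V=E\cup B_1\cup B_2\cup B_3$ has at most $n$ elements, and that $\mu\ge\log^{100}n$. Put $p=\mu^{-4\cdot10^6}$. Assume that the degrees in $B_i$ are at most $d_i$, that $|B_i|\le\mu|E|/d_i$, that there is no dense piece, and that
\[
\min\big\{d_1,\ (d_1d_2)^2/d_3,\ |E|/d_3\big\}\ge p^{-10}.
\]
Then there is a $3$-regular subhypergraph.
\end{lemma}

\begin{proof}
Regard $E$ as a bipartite multigraph on $B_1\cup B_2$, and call the third vertex of an edge its \emph{colour}. Put
\[
l=\lceil\log^6n\rceil,\qquad\lambda=p/d_3,\qquad m=\mu^2\lambda|E|,\qquad\Lambda=\mu^{20}.
\]
Then $p=w^{20}$.

\medskip\noindent\emph{The system.}
There are two kinds of particles. A \emph{port} is a pair $(e,z)$ with $e\in E$ and $z\in\mathbb Z_3$; its support consists of $e$ and its three vertices. A \emph{colour particle} is a pair $(c,z)$ with $c\in B_3$ and $z\in\mathbb Z_3\setminus\{0\}$; its support is $\{c\}$.

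A move is a cycle
\[
e_1,f_1,g_1,f_1',\ e_2,f_2,g_2,f_2',\ \dots,\ e_l,f_l,g_l,f_l'
\]
with distinct colours, in which each $e_i$ is traversed from $B_1$ to $B_2$, together with a \emph{residue} in $\mathbb Z_3$ on each edge. Rotations by four places are identified. The input consists of the edges $e_i$, as ports with their residues, and of the colours of those $f_i,g_i,f_i'$ whose residue is nonzero, as colour particles with these residues. To obtain $\sigma a$, add $1$ to the residues of all $f_i,g_i,f_i'$ and rotate by two places, so that the $g_i$ become the ports. In six applications of $\sigma$, each $f_i,f_i'$ is increased six times and each $e_i,g_i$ three times. The conditions of Definition \ref{system} follow.

Say that a move \emph{lays} the edges $f_i,g_i,f_i'$. We claim that the edges laid by a route as in Lemma \ref{closing} form a $3$-regular hypergraph. They are distinct, because laying an edge introduces it.

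A vertex of $B_1\cup B_2$ receives two edges when it is introduced. It then lies in a port until the next move containing it, which gives it one more edge and releases it. As the route is closed and the vertex is introduced at most once, its degree is $0$ or $3$.

Give each colour the residue of the particle containing it, or $0$ if there is none. This residue increases by $1$ when an edge of the colour is laid, and is otherwise unchanged. Each increase from $0$ introduces the colour. So its degree is also $0$ or $3$.

It remains to verify the hypothesis of Lemma \ref{closing}. Keep the edges which lie in $W=V_\delta$ together with their three vertices. Their number has mean $\delta^4|E|$ and variance at most $3d_3|E|$, so it is at least $|E|/\mu$ with probability $1-o(1)$. Fix such a $W$. We construct a chamber with this pool.

\medskip\noindent\emph{Random cycles.}
Repeatedly delete a vertex of $B_i$ $(i=1,2)$ of degree less than $d_i/\mu^3$, or split a component along a cut of conductance less than $1/(20\log n)$. The first operation removes at most $2|E|/\mu^2$ edges in all. Charge each cut to the edge-ends on its smaller side. Each end is charged at most $\log_22n$ times, so the second operation removes at most a quarter of the edges.

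We are left with a multigraph $G$ with $e(G)\ge|E|/(2\mu)$. By Cheeger's inequality, after at least $\log^4n$ steps the random walk on a component is within a factor $1+o(1)$ of the stationary distribution on the appropriate side.

Since there is no dense piece, any two vertices of the hypergraph lie in fewer than $\mu$ edges. Hence:
\begin{equation}\label{step}
\parbox{0.85\textwidth}{a step of the walk has a prescribed edge, endpoint or colour with probability at most $\mu^4/d_1$.}
\end{equation}
For a vertex $v$, consider the at most $d_3^4$ edges on walks of length three from $v$. By Theorem \ref{pyber}, all their subgraphs have average degree at most $\mu^4$. Fix an orientation of these edges with out-degrees at most $\mu^4$. A walk of length three from $v$ is \emph{light} if it goes against this orientation at every step. At most $\mu^{12}$ light walks from $v$ end at any given vertex. A random walk of length three is light with probability at least $1-3\mu^7/d_1$.

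Choose a component with probability proportional to its number of edges. In it, choose a closed walk of length $4l$ starting in $B_1$, with probability proportional to the product of the reciprocals of the degrees along it. Add independent uniform residues. By the mixing estimate:
\begin{equation}\label{bridge}
\parbox{0.85\textwidth}{any part of the closed walk which omits $\log^4n$ consecutive steps has, up to a factor $1+o(1)$, the law of the stationary random walk.}
\end{equation}
Call the walk \emph{valid} if it is a cycle with distinct colours, and all its subwalks of length three, in both directions, are light. By \eqref{step} and \eqref{bridge}, this has probability $1-o(1)$. Let $\nu(a)$ be the probability that the walk is valid and represents the move $a$. Then $\nu(\sigma a)=\nu(a)$.

\medskip\noindent\emph{The chamber.}
Give ports weight $\lambda$ and colour particles weight $p$, and let $\wt(x)$ be the product of the weights in $x$. Put
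\[
M=\lambda|E|/\mu^{16},\qquad r(a)=M\nu(a)/\wt(\inp(a)).
\]
Let $\pi_0$ be the distribution proportional to $\wt$ on the states formed from edges and colours of $G$. Under $\pi_0$, a set $J$ of particles is present with probability at most $\wt(J)$.

A \emph{segment} $s$ is a subpath $e_i,f_i,g_i,f_i',e_{i+1}$ of a valid move, with its residues. Its input $\inp(s)$ consists of its two ports and at most three colour particles. Let $\new(s)$ consist of its three middle edges, the ends of $g_i$, and the colours of the middle edges of residue zero. Thus $|\new(s)|\le8$, and $\new(a)$ is the union of these sets over the segments of $a$.

Let $P(s)$ be $3^{-4}$ times the product of the reciprocals of the degrees of the four inner vertices of $s$. This is the probability that the random walk with residues follows $s$ from either of its ports, and $P(s)\le3^{-4}\mu^{12}/(d_1d_2)^2$. By lightness,
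\begin{equation}\label{twoports}
\sum\{P(s):s\text{ has two prescribed ports}\}\le\mu^{24}/(d_1d_2)^2 .
\end{equation}
Put $\varrho(s)=\lambda P(s)/\wt(\inp(s))$ and $w_0=\mu^{13}p$. Call a set $x$ of particles \emph{typical} if $|x|\le m$ and the following hold, where all sums are restricted to moves and segments with inputs contained in $x$.
\begin{enumerate}
\item[(a)] For each port and each of the two directions, $\sum\varrho(s)\le1+1/l$, summing over the segments which leave the port in that direction.
\item[(b)] If $I$ is a single port, or a run of at most $l/2+1$ consecutive segments, then $\sum_{a\supseteq I}r(a)\le\mu^{-14}\prod_{s\in I}\varrho(s)$. For a port the product is empty.
\item[(c)] For each $v\in V$, we have $\sum_{s:\,v\in\new(s)}\varrho(s)\le w_0$.
\end{enumerate}

\begin{claim}\label{typical}
Let $Y$ have law $\pi_0$, and let $K_0$ be a fixed set of at most $4l$ particles. Then $Y\cup K_0$ is typical with probability $1-o(1)$, uniformly in $K_0$.
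\end{claim}

\begin{proof}
We have $\Ex|Y|\le3\lambda|E|+2p|B_3|=o(m)$ and $4l=o(m)$. Each sum in (a)--(c) has the form $\Sigma(x)=\sum_Jc_J\mathbf 1[J\subseteq x]$, with $c_J\ge0$ and $|J|\le4l$. Put
\[
\Sigma^*=\max_{|K|\le\mu}\sum_Jc_J\wt(J\setminus K).
\]
For $t=\lfloor\mu/(4l)\rfloor$, expanding one factor at a time gives $\Ex\,\Sigma(Y\cup K_0)^t\le(\Sigma^*)^t$. So the sum exceeds $(1+\frac1{2l})\Sigma^*$ with probability at most $\exp(-\mu/(20l^2))$. There are $n^{O(l)}$ sums, so it suffices to bound each $\Sigma^*$. Fix $K$ with $|K|\le\mu$.

For (a), let $\Pi(s)$ be the product of the reciprocal weights of the particles in $K\cap\inp(s)$, omitting the initial port. Then $1\le\Pi(s)\le\lambda^{-1}p^{-3}\le n$. By \eqref{step} and \eqref{twoports},
\begin{equation}\label{onesegment}
\sum_sP(s)\Pi(s)^{1+1/\log n}\le1+\ee p^{-3}\Big(\frac{3\mu^5}{d_1}+\frac{\mu^{25}}{\lambda(d_1d_2)^2}\Big)\le1+p .
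\end{equation}
In particular $\Sigma^*\le1+p$, which suffices.

For (b), condition the closed walk on starting with $I$. Let $\Pi$ be the product of the reciprocal weights of its input particles that lie in $K$ and outside $I$, or $0$ if the walk is not valid. Outside $I$, choose $j=\lceil\log n\rceil+1$ disjoint runs of $\lceil\log^4n\rceil$ segments. Define $\Pi_i$ like $\Pi$, omitting the particles interior to the $i$th run. Each particle is omitted at most once, so
\[
\Pi\le\prod_{i=1}^j\Pi_i^{1/(j-1)}\le\frac1j\sum_{i=1}^j\Pi_i^{j/(j-1)} .
\]
By \eqref{bridge}, the walk outside the $i$th run has, up to a factor $1+o(1)$, the law of two independent walks from the ends of $I$. So \eqref{onesegment} gives $\Ex\Pi\le(1+o(1))(1+p)^l\le2$. The closed walk starts with $I$ with probability $(1+o(1))\prod_{s\in I}P(s)/(3e(G))$, and each move has $l$ representatives. Hence
\[
\Sigma^*\le\frac{Ml}{\lambda e(G)}\prod_{s\in I}\varrho(s)\le2l\mu^{-15}\prod_{s\in I}\varrho(s),
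\]
which suffices.

For (c), we must bound $\lambda\sum_sP(s)/\wt(K\cap\inp(s))$. At most $3^6d_3(d_1d_2)^2$ segments have $v\in\new(s)$. So those whose input avoids $K$ contribute at most $9\mu^{12}p$. Suppose next that the input meets $K$ in colour particles only. Then some middle edge has at most $\mu^2$ choices in this count, in place of some $d_i$. These segments contribute at most $9\mu^{12}p\cdot3\mu^2p^{-3}/d_1$. By \eqref{step}, the segments with exactly one port in $K$ contribute $O(\mu^5p^{-3}/d_1)$. By \eqref{twoports}, those with both ports in $K$ contribute at most $\mu^{26}p^{-3}/(\lambda(d_1d_2)^2)$. Thus $\Sigma^*\le10\mu^{12}p$, which suffices.
\end{proof}

\begin{claim}\label{tame}
Every typical state $x$ satisfies {\rm(T1)} and {\rm(T2)}.
\end{claim}

\begin{proof}
Consider only moves and segments with inputs contained in $x$. By (b), the moves which contain $v$ in a port have total rate at most $\mu^{-14}$. By (b) and (c), those which introduce $v$ have total rate at most $\mu^{-14}w_0$. If a segment contains $v$ in a colour particle, changing that residue to zero puts $v$ in $\new(s)$ and multiplies $\varrho(s)$ by $p$. So the remaining moves containing $v$ have total rate at most $\mu^{-14}w_0/p=1/\mu$. This proves (T1).

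For (T2), let $\cS$ be the set of segments with $\new(s)\cap S\ne\emptyset$. By (c), $\sum_{s\in\cS}\varrho(s)\le w_0|S|$. For a port $\xi$, let $\gamma(\xi)$ be the sum of $\varrho(s)$ over the segments of $\cS$ containing $\xi$. For a move $a$, let $\gamma(a)$ be the sum of $\gamma$ over its ports, and let $k(a)$ be the number of its segments in $\cS$. Each family $F$ in (T2) has $\sum_Fk(a)\ge|S|/8$ and $\sum_F\gamma(a)\le2w_0|S|$. With $\kappa=w_0^{-1/2}$, it follows that
\begin{equation}\label{cover}
\sum_F\prod_{a\in F}r(a)\le\kappa^{-|S|/8}\ee^{2|S|}\exp\Big(\sum_{s\in\cS}\sum_{a\supseteq s}r(a)\kappa^{k(a)}\ee^{-\kappa^2\gamma(a)}\Big).
\end{equation}

Fix $s\in\cS$. Split the other segments of $a$ into two runs of length at most $l/2$, which leave $s$ in opposite directions. Let $A_+$ and $A_-$ be the products, over the segments $s'$ of these two runs, of $\kappa^{2\cdot\mathbf 1[s'\in\cS]}\ee^{-\kappa^2\gamma(\xi)}$, where $\xi$ is the port that $s'$ leaves. Then
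\[
\kappa^{k(a)}\ee^{-\kappa^2\gamma(a)}\le\kappa\sqrt{A_+A_-}\le\kappa(A_++A_-)/2 .
\]
By (a), for each port $\xi$ and each direction,
\[
\sum_{s'}\varrho(s')\kappa^{2\cdot\mathbf 1[s'\in\cS]}\le1+1/l+\kappa^2\gamma(\xi)\le(1+1/l)\ee^{\kappa^2\gamma(\xi)}.
\]
Applying (b) to $s$ together with one run, and summing one segment at a time, we get $\sum_{a\supseteq s}r(a)A_\pm\le(1+1/l)^l\varrho(s)$. So the double sum in \eqref{cover} is at most $3\kappa w_0|S|\le|S|$. The right side of \eqref{cover} is then at most $(\ee^3w_0^{1/16})^{|S|}\le w^{|S|}$.
\end{proof}

Let $\pi_\tau$ be $\pi_0$ conditioned on being typical. By Claim \ref{tame}, $\tau=(W,r,\pi_\tau)$ is a chamber. (A move with rate above $1$ has its input in no typical state, so its rate may be reset to zero.)

Choose a closed walk as above and, independently, a state $Y$ with law $\pi_0$. The particles containing any one vertex have total weight $O(p)$. Together with Claim \ref{typical}, this shows that with probability $1-o(1)$ the walk is a valid move $a$, the state $Y$ avoids $V(a)$, and all the states $Y\cup\inp(\sigma^ia)$ are typical. These states then form a line with flow at least $M\nu(a)\pi_0(Y)/6$. Each line arises from at most six pairs $(a,Y)$. Hence $h(\tau)\ge M/40\ge m/\Lambda$, and Lemma \ref{closing} applies.
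\end{proof}

\subsection{From graphs to hypergraphs}

\begin{proof}[Proof of Theorem \ref{main}]
The lower bound is the case $k=3$ of Theorem \ref{lower}. For the upper bound, put $L=\log\log n$, $x_*=\log(1+\sqrt3)$ and $c=1/x_*$. Fix a small $\eps>0$. Assume, for a contradiction, that $G$ has $n$ vertices, $\lceil(c+4\eps)nL\rceil$ edges, and no cubic subgraph. Put
\[
\zeta=\frac1{2+\sqrt3},\qquad\eps'=(1+\zeta)\Big(x_*-\frac1{c+\eps}\Big),\qquad\gamma=10^{-11}\eps',\qquad J=3\lceil\log_{1.01}(4/\gamma)\rceil .
\]

Let $B$ be the set of vertices of degree more than $\exp(\log^\eta n)$, where $\eta>0$ is a small constant. By Theorem \ref{js}, at most $\eps nL$ edges avoid $B$, and $o(n)$ edges lie inside $B$. Let $A$ be the set of vertices outside $B$ which have at least $N=\lceil(c+2\eps)L\rceil$ neighbours in $B$. At least $\eps nL/2$ edges join $A$ to $B$, so Theorem \ref{js} gives $|A|=\Omega(n)$.

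\medskip\noindent\emph{Choosing three neighbours.}
For $a\in A$, list $N$ of its neighbours in $B$ in order of degree, and let $s_1\le\dots\le s_N$ be the values of $\log\log\deg$ on them. These lie in $[0,L]$. By Corollary \ref{separate}, at least half of the vertices $a$ satisfy $s_{i+2}\ge s_i+\log1.01$ for all $i$. Consider such an $a$, and put $x_i=s_{i+1}-s_i$. By averaging, there is an $i\le N-J-200$ with
\begin{equation}\label{gap}
x_{i+1}+\zeta x_i\le\frac{1+\zeta}{c+\eps}=(1+\zeta)x_*-\eps'.
\end{equation}
The function $\psi(x)=\log(1+\ee^{-x})$ is convex, with $\psi'(x_*)=-\zeta$ and $\psi(x_*)-x_*=-\log2$. Hence
\[
\log\frac{\ee^{s_i}+\ee^{s_{i+1}}}{\ee^{s_{i+2}}}=\psi(x_i)-x_{i+1}\ge\psi(x_*)-\zeta(x_i-x_*)-x_{i+1}\ge\eps'-\log2 .
\]
Also $s_{i+2}-s_i\le5$ by \eqref{gap}, and $s_{i+2}\le L-99\log1.01\le L-\log2$.

Keep the $J+3$ neighbours of $a$ in positions $i,\dots,i+J+2$. Round their degrees up to powers of two, and keep only the vertices $a$ with the most common resulting sequence $d_1\le\dots\le d_{J+3}$. Then
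\begin{equation}\label{degrees}
(d_1d_2)^2\ge d_3^{1+\eps'/2},\qquad d_1\ge d_3^{1/200},\qquad d_3\le2\sqrt n .
\end{equation}
A random partition of $B$ now gives disjoint sets $B_1,\dots,B_{J+3}$ and a set $E_0\subseteq A$, with $|E_0|\ge n/\log^{O(1)}n$, such that the $j$th kept neighbour of each $a\in E_0$ lies in $B_j$, and the degrees in $B_j$ lie in $(d_j/2,d_j]$. In particular,
\begin{equation}\label{sizes}
|B_j|d_j\le4e(G)\le|E_0|\log^{O(1)}n .
\end{equation}
From now on, neighbours are kept neighbours. Regard $E_0$ as the edge set of a hypergraph on $B_1\cup B_2\cup B_3$. Put $\mu=\lceil d_3^\gamma\rceil$, which exceeds every fixed power of $\log n$.

\medskip\noindent\emph{Removing dense pieces.}
Let $Q\subseteq E_0$ be a dense piece. For $j\ge4$, let $Q_j$ consist of the elements of $Q$ whose neighbour in $B_j$ has at most $\mu$ neighbours in $Q$. Then some $j$ has $|Q_j|\ge|Q|/(2J)$. Otherwise, half of the elements of $Q$ would have $J$ neighbours whose degrees into $Q$ lie in $(\mu,d_3^4]$. By the choice of $J$, three of these degrees would lie in an interval $[x,x^{1.01}]$, contradicting Corollary \ref{separate}.

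Start with empty sets $F_4,\dots,F_{J+3}$. Call $a\in E_0$ \emph{spoiled} if it is adjacent to a vertex of the $\mu$-regular multigraph of a previously chosen piece, or if for some $j$ its neighbour in $B_j$ has at least $\mu$ neighbours in $F_j$. While the unspoiled elements contain a dense piece $Q$, choose it, take $j$ as above, and add $Q_j$ to $F_j$.

Associate with each element of $F_j$ its two vertices in its piece and its neighbour in $B_j$. This gives a hypergraph with maximum degree at most $2\mu$ and at most $4J|F_j|/\mu+|B_j|$ vertices. It has no $3$-regular subhypergraph, so Lemma \ref{sunflower} gives $|F_j|\le4\mu^{0.9}|B_j|$. By \eqref{sizes}, the number of spoiled elements is at most
\[
\sum_{j\ge4}\frac{|F_j|}{\mu}(4Jd_3+d_j)=o(|E_0|).
\]

When the process stops, the set $E$ of unspoiled elements has no dense piece, and $|E|\ge|E_0|/2$. By \eqref{degrees}, \eqref{sizes} and the choice of $\gamma$, it satisfies all the assumptions of Lemma \ref{window}. So it has a $3$-regular subhypergraph, whose incidence graph is a cubic subgraph of $G$. This is a contradiction.
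\end{proof}

\section{The lower bound for $k$-regular subgraphs}\label{construction}

We use the random graph of \cite{PRS}, with the layers as close together as the first moment allows. Variants of it appear in \cite{CJMM}.

\begin{proof}[Proof of Theorem \ref{lower}]
Fix $b>b_k$, and put $L=\log\log n$ and $t_i=b^{i-1}L$. Let $N$ be the largest index with $t_N\le\log n$, so that $N=(1+o(1))L/\log b$. Take disjoint sets $B_1,\dots,B_N$ with $|B_i|=\lceil n\ee^{-t_i}\rceil$, and let $A$ consist of the remaining $(1-o(1))n$ vertices. Each vertex of $A$ chooses one neighbour in each $B_i$, uniformly and independently. The graph has $(1+o(1))nL/\log b$ edges. We show that, with probability $1-o(1)$, it has no $k$-regular subgraph.

Such a subgraph has $m$ vertices in $A$ and $m_i$ vertices in $B_i$, where $\sum m_i=m$ and $m_i\le m/k$. Fix a small $\eta>0$, and put $T=\log(4n/(\eta m))$. The layers with $t_i>T$ contain at most $\eta m$ vertices in all. In particular, $T\ge t_1=L$. Listed in increasing order, the numbers $T-t_i$ with $t_i\le T$ are at least $T(1-b^{-s})$ for $s=0,1,\dots$. Therefore
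\begin{equation}\label{cost}
\sum_{t_i\le T}m_i(T-t_i)\ge mT\Big(\frac1k\sum_{s=1}^{k-1}(1-b^{-s})-\eta\Big).
\end{equation}

There are at most $(\ee n/m)^mN^{km}$ ways to choose the $m$ vertices of $A$ and the $k$ layers used by each of them. This choice determines the $m_i$. The probability that, for every $i$, the $km_i$ chosen edges to $B_i$ all end in some set of $m_i$ vertices is at most
\[
\prod_i\binom{|B_i|}{m_i}\Big(\frac{m_i}{|B_i|}\Big)^{km_i}\le\ee^m\prod_i\Big(\frac{m_i}{|B_i|}\Big)^{(k-1)m_i}.
\]
We have $m_i/|B_i|\le\min\{1,(4/\eta)\ee^{t_i-T}\}$. By \eqref{cost}, the probability that there is a $k$-regular subgraph with this value of $m$ is at most
\[
\exp\Big(mT\Big(1-\frac{k-1}{k}\sum_{s=1}^{k-1}(1-b^{-s})+k\eta\Big)+O(m\log N)\Big).
\]
As $b>b_k$, the coefficient of $mT$ is a negative constant when $\eta$ is small. Since $T\ge L$ and $\log N=o(L)$, the bound is $\ee^{-\Omega(mL)}$, and its sum over $m\ge1$ is $o(1)$. Letting $b$ tend to $b_k$ completes the proof.
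\end{proof}

\end{document}
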